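# Multiplicative chaos for critical branching in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a multiplicative chaos measure on the $a$-thick points of four-dimensional super-Brownian motion, for every $a$ in the subcritical range $(0,4)$. We show that it is the scaling limit of the thick points of critical branching Brownian motion, whose volume at scale $R$ is of order $R^{4-a}(\log R)^{a-1}$. This answers a question of Berestycki, Hutchcroft and Jego, who found the exponent $4-a$. The proof analytically continues the moment generating function of the occupation measure.

## 1 Introduction

### 1.1 Main results

The main result of this article, Theorem 9, constructs a random measure $M_a$ on the $a$-thick points of four-dimensional super-Brownian motion, for every $0<a<4$. These are the points around which a ball of radius $r$ has occupation measure asymptotic to $\frac a4r^4\log^2(1/r)$. The measure is the limit of normalised Lebesgue measure on approximately thick points. It is also the renormalised exponential of the square root of the occupation density. Its dimension is $4-a$. The second result, Theorem 10, shows that the thick points of critical branching Brownian motion converge in law to an explicit multiple of $M_a$. The precise statements are given in Section 4.

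Dimension four is critical for these processes. Le Gall and Merle [17] showed that the occupation measure of a small ball, given that it is hit, is asymptotically exponential. Tail bounds for branching random walk, up to constants in the exponent, appear in [2, 3]. The closest work is that of Berestycki, Hutchcroft and Jego [7]. They proved that branching Brownian motion has $R^{4-a+o(1)}$ thick points when thickness counts first entrances to a ball, with more partial results for the occupation measure.

For planar Brownian motion, measures on thick points were constructed in [5, 1, 13], and were identified as scaling limits in [14]. The introduction of [7] asks whether these developments have four-dimensional analogues. To our knowledge, no such measure had been constructed for any $a$. We do not treat the critical value $a=4$, lattice models, or the loop-soup constructions also mentioned in [7].

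Our moment recursion (2.1) is related to the many-to-few formula at different times of Harris, Horton, Kyprianou and Powell [10], which extends [11]. For superprocesses, the corresponding moment formulae go back to Dynkin [8]. The $k$-th power of the occupation measure is a $k$-fold sum over the population at $k$ different times. A thick point corresponds to about $a\log(1/r)$ spines, so we must let $k$ grow. We do this by continuing the generating function in $k$ analytically.

Several other ideas are borrowed. The truncated second moment argument follows Berestycki [6] and Jego [13]. Bessel-type series for loop-soup chaos appear in [15]. The contours are those of singularity analysis [9], and the use of band-limited functions follows Stone [20]. Singular solutions of $\Delta u+u^2=0$ in $\mathbb R^4$ were studied by Aviles [4], and correcting approximate solutions in weighted spaces is a standard method; see [18]. A double-logarithmic shift like the one in (2.3) was found for first entrances in [7].

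### 1.2 Set-up and assumptions

Fix a finite measure $\mu$ on $\mathbb R^4$. For $\varepsilon\in(0,1]$, start particles from a Poisson process of intensity $\mu/\varepsilon$. Each moves as a standard Brownian motion, splits in two at rate $1/\varepsilon$, and dies at rate $1/\varepsilon$. Let $X_t$ give mass $\varepsilon$ to each particle alive at time $t$. For $\varepsilon=0$, let $X$ be super-Brownian motion from $\mu$, with log-Laplace equation $\partial_tu=\frac12\Delta u-u^2$. In both cases the law is $\mathbb P=\mathbb P^\varepsilon$, and the occupation measure is
$$\mathcal I=\int_0^\infty X_t\,dt .$$

We use the following standard facts [16, 19].

* **(F1)** The measure $\mathcal I$ is finite, and its law under $\mathbb P^\varepsilon$ converges weakly to its law under $\mathbb P^0$ as $\varepsilon\to0$.
* **(F2)** For $\varepsilon=0$, the process $X$ is weakly continuous. Given its past at time $t$, the measure $\int_t^\infty X_s\,ds$ is the sum of the atoms of a Poisson process with intensity $\int X_t(dy)\,\mathbb N_y$. The canonical measure $\mathbb N_y$ is the translate of $\mathbb N_0$, and $\mathbb N_0[F(\mathcal I)]=s^{-2}\mathbb N_0[F(s^4\mathcal I(\cdot/s))]$ for $s>0$.

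**Assumption 1.** The set $D\subset\mathbb R^4$ is open, and $x\mapsto\int|x-y|^{-2}\mu(dy)$ is locally bounded on $D$.

One may always take $D$ to be the complement of the support of $\mu$. If $\mu$ has a bounded density, one may take $D=\mathbb R^4$.

Write $\|\cdot\|$ for the supremum norm and $B(x,r)$ for the open ball. Set
$$\chi_{x,r}=4r^{-4}\mathbf 1_{B(x,r)},\qquad Y_{x,r}=\langle\chi_{x,r},\mathcal I\rangle,\qquad L=\log(1/r),\qquad l=\log(1/\rho).$$
**Every radius $r$ at which $Y$ is evaluated is assumed small and to satisfy $\varepsilon\le2r^2$.** Subject to this, all bounds and limits are uniform in $\varepsilon$.

Let $P_t$ be the Brownian semigroup, $G_0=\int_0^\infty P_t\,dt$ and $G=\int_0^\infty e^{-t}P_t\,dt$. The kernel of $G_0$ is $(2\pi^2)^{-1}|x-y|^{-2}$. Thus $G_0\chi_{0,r}\le2r^{-2}$, and
$$G_0\chi_{0,r}(y)=|y|^{-2}\quad(|y|\ge r),\qquad G_0|\cdot|^{\delta-4}=\frac{2}{\delta(2-\delta)}|\cdot|^{\delta-2}\quad(0<\delta\le1).\tag{1.1}$$

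### 1.3 Outline

Section 2 introduces a subcritical measure $\mathbb Q$, the moment recursion, and the series that approximates the chaos. Section 3 estimates the first two moments of this series. Section 4 states and proves the results on thick points.

## 2 Spines and a change of measure

### 2.1 The measure $\mathbb Q$

Let $\mathbb Q=\mathbb Q^\varepsilon$ be the law obtained by adding killing at rate one. For $\varepsilon=0$, the branching mechanism becomes $u^2+u$.

**Lemma 1.** *(a) The laws $\mathbb Q^0$ and $\mathbb P^0$ are equivalent. The canonical measure under $\mathbb Q^0$ is $\widetilde{\mathbb N}_y=e^{-\langle1,\mathcal I\rangle/4}\,\mathbb N_y$.*

*(b) If $\varepsilon_n\to0$ and $\mathbb Q^{\varepsilon_n}(E_n)\to0$, then $\mathbb P^{\varepsilon_n}(E_n)\to0$.*

*Proof.* Both processes die out, so Dawson's Girsanov theorem [19] gives $d\mathbb Q^0/d\mathbb P^0=\exp(\langle1,\mu\rangle/2-\langle1,\mathcal I\rangle/4)$. This proves (a).

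For $\varepsilon>0$ the density is $(1+\varepsilon)^N e^{-\langle1,\mathcal I\rangle/\varepsilon}$, where $N$ is the number of deaths. Its logarithm is at least
$$\log(1+\varepsilon)\big(N-\varepsilon^{-2}\langle1,\mathcal I\rangle\big)-\tfrac12\langle1,\mathcal I\rangle .$$
The first term is the terminal value of a $\mathbb P^\varepsilon$-martingale with predictable quadratic variation at most $\langle1,\mathcal I\rangle$. By (F1) and Lenglart's inequality, this lower bound is tight under $\mathbb P^{\varepsilon_n}$. Part (b) follows. ∎

### 2.2 Spines at different times

For a bounded measurable complex function $f$, define
$$\mathsf T_fu=G\big(u^2+f(1+\varepsilon u)\big).$$
If $\|f\|<1/8$, then $\mathsf T_f$ is a contraction of the ball $\{\|u\|\le1/4\}$. Its fixed point $u_f$ is holomorphic in $f$, and $\|u_f\|\le2\|f\|$.

**Lemma 2 (Moments).** *If $\|f\|<1/8$, then $\mathbb Q[e^{\langle f,\mathcal I\rangle}]=e^{\langle u_f,\mu\rangle}$. Moreover $u_f=\sum_{k\ge1}v_k$, where*
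$$v_1=Gf,\qquad v_k=G\Big(\sum_{j=1}^{k-1}v_jv_{k-j}+\varepsilon fv_{k-1}\Big).\tag{2.1}$$
*For $\varepsilon=0$, we have $\widetilde{\mathbb N}_y[\langle f,\mathcal I\rangle^k]=k!\,v_k(y)$.*

*Proof.* For real $f\le0$, the expectation has the form $e^{\langle u,\mu\rangle}$ with $u=\mathsf T_fu$. This follows by conditioning on the first branching event if $\varepsilon>0$, and from Iscoe's formula [12] if $\varepsilon=0$. Jensen's inequality gives $Gf\le u\le0$, so $u=u_f$.

Taking $f$ constant shows that $\langle1,\mathcal I\rangle$ has exponential moments of every order below $1/8$. Both sides are therefore holomorphic on $\{\|f\|<1/8\}$, and they agree there. Comparing terms of degree $k$ gives the other assertions. ∎

Formula (2.1) is the many-to-few formula integrated over the $k$ sampling times. The spines travel together until they split into two groups, or until one of them reaches its sampling time. The second possibility gives the last term. In the language of [10], it comes from skeletons that are not separated. It produces the constant $e^{8a/3}$ in Theorem 10.

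### 2.3 Summing over the number of spines

For $a\in\mathbb C$ and $y\ge0$, let
$$\Phi_a(y)=\sum_{k\ge1}\frac{a^{k-1}y^k}{k!\,(k-1)!}=\sqrt{y/a}\;I_1(2\sqrt{ay})=\frac1{2\pi i}\oint e^{a\xi+y/\xi}\,d\xi.\tag{2.2}$$
Here $I_1$ is the modified Bessel function, and the contour winds once around the origin. Our approximation to the chaos is
$$m_a(x,r)=e^{-a\ell_r}\Phi_a(Y_{x,r}),\qquad \ell_r=L+\log(1+L)+\frac{4\varepsilon}{3r^2}.\tag{2.3}$$
By (2.2) and Lemma 2, moments of $m_a$ are contour integrals of $e^{\langle u_f,\mu\rangle}$. To move the contours, we continue $u_f$ beyond the region $\|f\|<1/8$.

## 3 Moment estimates

### 3.1 One ball

Fix $\alpha\in(0,\pi/4]$ and a large constant $A_0=A_0(\alpha)$. For $T\ge0$, set
$$\Omega_T=\Big\{z\in\mathbb C:\ |z|>A_0,\ \ |z+t|>\frac\alpha6(|z|+t)\text{ for }0\le t\le T\Big\}\cup\{\infty\}.$$
This set is open. It is stable under $z\mapsto sz$ for $s\ge1$, and hence connected.

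**Lemma 3.** *Let $T\ge0$ and $\sigma\in[0,2]$. For $z\in\Omega_T$ there are a number $\theta(z)$ and a radial function $V\in C^1(\mathbb R^4)$, holomorphic in $z$, such that*
$$-\tfrac12\Delta V=\theta\chi_{0,e^{-T}}(1+\sigma e^{-2T}V)+\mathbf 1_{B(0,1)}V^2,\qquad V(y)=z^{-1}|y|^{-2}\ \text{ for }|y|\ge1 .$$
*They satisfy $|\theta|\le C/|z|$ and $|V(y)|\le C|z|^{-1}(|y|\vee e^{-T})^{-2}$. For $z\neq\infty$, the function $Z_T=1/\theta$ satisfies*
$$|Z_T(z)-z-T-\log(1+T)|\le\log|z|+C.\tag{3.1}$$
*Here $C$ depends only on $\alpha$. As $T\to\infty$,*
$$Z_T(z)-T-\log(1+T)-4\sigma/3\longrightarrow Z(z)\tag{3.2}$$
*for some function $Z$, uniformly in $\sigma$ and on bounded subsets of $\bigcap_T\Omega_T$. Finally, $V(y)$ does not depend on $T$ or $\sigma$ once $e^{-T}\le|y|$.*

*Proof.* **The annulus.** For $e^{-T}\le|y|\le1$, put $V(y)=|y|^{-2}w(\log(1/|y|))$. The equation and the matching at $|y|=1$ become
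$$w''+2w'+2w^2=0,\qquad w(0)=1/z,\quad w'(0)=0 .$$
With $\zeta=1/w$ and $p=\zeta'$, this reads $p'=2(1-p)+2p^2/\zeta$, with $\zeta(0)=z$ and $p(0)=0$. In particular,
$$\zeta(t)+\tfrac12p(t)=z+t+\int_0^t\frac{p^2}{\zeta}.\tag{3.3}$$

Consider the maximal initial interval on which $|\zeta(t)|\ge\frac\alpha{12}(|z|+t)$. We may assume that this lower bound exceeds $10$. Then $|p-1|\le1$ on the interval, because $|p-1|$ has derivative at most $-2+8/10$ whenever it equals $1$. So (3.3) gives
$$|\zeta(t)-z-t|\le1+\frac{48}\alpha\log(1+t/|z|).$$
For $A_0$ large, the right-hand side is at most $\frac\alpha{24}(|z|+t)$. The interval is therefore all of $[0,T]$.

Variation of constants gives $|p-1|\le e^{-2t}+C/(|z|+t)$. Hence
$$\Big|\frac{p^2}\zeta-\frac1{z+t}\Big|\le Ce^{-2t}+C\,\frac{1+\log(1+t/|z|)}{(|z|+t)^2}.\tag{3.4}$$
The integral of the right-hand side over $[0,\infty)$ is bounded uniformly in $z$.

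**The inner ball.** Put $W(y)=e^{-2T}V(e^{-T}y)$ on $B=B(0,1)$, and evaluate $w,w',p,\zeta$ at $T$. Let $G_B$ be the Dirichlet Green operator of $-\frac12\Delta$ on $B$. The equation and the $C^1$ matching are equivalent to
$$W=w+G_BF,\qquad\frac1{2\pi^2}\int_BF=w+\tfrac12w',\qquad\text{where }F=4\theta(1+\sigma W)+W^2 .$$
The linearisation at zero is $W=w+\theta(1-|y|^2)$ and $\theta=w+w'/2$. The holomorphic implicit function theorem therefore gives a unique small solution $(\theta,W)\in\mathbb C\times C(\bar B)$, uniformly in $\sigma$. It is radial by uniqueness.

Since $w'=-pw^2$, we have $W=w(2-|y|^2)+O(|w|^2)$. Substituting in the second equation,
$$\theta=w-\Big(\frac p2+\frac{4\sigma}3+\frac{11}{24}\Big)w^2+O(|w|^3).$$
This proves the bounds on $\theta$ and $V$, which also make the singularity at $z=\infty$ removable. Inverting and using (3.3),
$$Z_T(z)=z+T+\int_0^T\frac{p^2}\zeta+\frac{4\sigma}3+\frac{11}{24}+O\Big(\frac1{|z|+T}\Big).$$
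On $\Omega_T$ we have $\int_0^T(z+t)^{-1}dt=\log(1+T/|z|)+O(1)$. Both (3.1) and (3.2) now follow from (3.4). ∎

For $r\le\rho\le1$, apply Lemma 3 with $T=\log(\rho/r)$ and $\sigma=\varepsilon/r^2$. Set $f=\theta(z)\chi_{x,r}$ and replace $V$ by $\rho^{-2}V((\cdot-x)/\rho)$. We call $(f,V)$ the *block* with centre $x$, radii $(r,\rho)$ and parameter $z$. It satisfies
$$-\tfrac12\Delta V=f(1+\varepsilon V)+\mathbf 1_{B(x,\rho)}V^2,\qquad|V|+\varepsilon|f|\le C|z|^{-1}|\cdot-x|^{-2},\tag{3.5}$$
and $V=z^{-1}|\cdot-x|^{-2}$ outside $B(x,\rho)$.

### 3.2 Several balls

Given $x_1,x_2$, possibly equal, set
$$d(y)=\min(1,|y-x_1|,|y-x_2|),\qquad\|h\|_\delta=\sup d^{2-\delta}|h| .$$
By (1.1), $Gd^{\delta-4}\le(5/\delta)\,d^{\delta-2}$ for $0<\delta\le1$. Below, $\mathsf T_f$ is applied only to functions with finite $\|\cdot\|_{\delta'}$ norm for some $\delta'>0$, so it is well defined. A *solution for $f$* is such a function $u$ with $u=\mathsf T_fu$.

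**Lemma 4.** *Let $0<\delta\le 1$. Suppose that $|U|+\varepsilon|f|\le\frac\delta{50}d^{-2}$ and $\|\mathsf T_fU-U\|_\delta\le\frac\delta{100}$. Then $\mathsf T_f^nU-U$ converges geometrically in $\|\cdot\|_\delta$ to a function $h$ with $\|h\|_\delta\le2\|\mathsf T_fU-U\|_\delta$. The function $u=U+h$ is a solution for $f$. If also $\|f\|<1/8$ and $\|U\|\le1/4$, then $u=u_f$.*

*Proof.* We have
$$\mathsf T_f(U+h)-\mathsf T_f(U+h')=G\big((2U+\varepsilon f+h+h')(h-h')\big).$$
On $\{\|h\|_\delta\le\delta/50\}$, the map $h\mapsto\mathsf T_f(U+h)-U$ thus has Lipschitz constant at most $\frac5\delta\cdot\frac{4\delta}{50}<\frac12$. It maps this ball into itself. The last assertion holds because $\mathsf T_f^nU\to u_f$ in that case. ∎

In our applications, $U$ and $f$ are holomorphic in some parameters, with locally uniform bounds. Each iterate is then holomorphic in these parameters, and so is $u$.

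**Lemma 5 (Adding a distant ball).** *Let $u_1$ be a solution for $f_1$. Suppose that $|u_1|+\varepsilon|f_1|$ is at most $d^{-2}/100$ everywhere, and at most $1/\eta$ on $B(x_2,\eta)$. Let $(f_2,V)$ be a block with centre $x_2$, radii $(r,1)$ and parameter $z$. If $|z|>A_1(\alpha,\eta)$, then Lemma 4 applies with $\delta=1$, $f=f_1+f_2$ and $U=u_1+V$, and it gives $\|h\|_1\le C/|z|$.*

*Proof.* Since $V=G(V-\frac12\Delta V)$, equation (3.5) gives
$$\mathsf T_fU-U=G\big(2u_1V+\varepsilon f_1V+\varepsilon f_2u_1+\mathbf 1_{B(x_2,1)^c}V^2-V\big).\tag{3.6}$$
Treating $B(x_2,\eta)$ and its complement separately, the function in brackets is bounded by $C|z|^{-1}d^{-2}\le C|z|^{-1}d^{-3}$. Both hypotheses of Lemma 4 hold for large $|z|$. ∎

For nearby balls we also need the spines that split at scales between $\rho$ and $1$.

**Lemma 6 (Nearby balls).** *Fix $\Lambda>1$ and let $\rho$ be small enough, depending on $\alpha$ and $\Lambda$. Suppose that $2\rho\le|x_1-x_2|\le6\rho$. For $i=1,2$, let $(f_i,V_i)$ be a block with centre $x_i$, radii $(r,\rho)$ and parameter $z_i$. On the domain*
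$$z_1,z_2\in\Omega_T,\qquad|\lambda|<\Lambda,\qquad\operatorname{Re}\lambda+\frac l{|z_1|}+\frac l{|z_2|}<1-\frac1\Lambda,\tag{3.7}$$
*Lemma 4 gives a solution $u$ for $f=f_1+f_2+\lambda l^{-1}\chi_{x_1,\rho}$. It is holomorphic in $(z_1,z_2,\lambda)$, equals $u_f$ near $(\infty,\infty,0)$, and satisfies $|u|+\varepsilon|f|\le Cl^{-1}d^{-2}$. The same holds for a single block, that is, with $z_2=\infty$ and $x_2=x_1$.*

*Proof.* Write $s=|\cdot-x_1|$, $t=\log(s/\rho)$ and $q=1/z_1+1/z_2+\lambda/l$. Choose a smooth function $\beta$ with

* $\beta=0$ on $(-\infty,0]$, $\beta'=1$ on $[1,l-1]$, and $\beta'=0$ on $[l,\infty)$;
* $0\le\beta'\le1$ and $|\beta''|\le C$.

Define
$$\omega(t)=\frac q{1-q\beta(t)},\qquad U=V_1+V_2+\lambda l^{-1}G_0\chi_{x_1,\rho}+s^{-2}(\omega-q).$$
By (3.7), we have $|z_i|\ge l/(\Lambda+1)$ and $\operatorname{Re}(1-q\beta)\ge1/\Lambda$. Hence $|\omega|\le C/l$ and $|U|+\varepsilon|f|\le Cl^{-1}d^{-2}$.

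The function $U$ and its Laplacian are bounded. Therefore $\mathsf T_fU-U=G(S-U)$, where
$$S=U^2-\sum_i\mathbf 1_{B(x_i,\rho)}V_i^2+\varepsilon\Big(fU-\sum_if_iV_i\Big)-s^{-4}\big(\omega'-\tfrac12\omega''\big).$$
We bound $S$ in three regions, using $\omega'=\beta'\omega^2$.

* If $s\le12\rho$, then $|S|\le Cl^{-2}\rho^{-2}d^{-2}$. Indeed, $U-V_i=O(l^{-1}\rho^{-2})$ on $B(x_i,\rho)$, and $U=O(l^{-1}\rho^{-2})$ outside these balls.
* If $12\rho\le s\le1/e$, then $U=s^{-2}\omega+O(l^{-1}\rho s^{-3})$, $\omega'=\omega^2$ and $\omega''=2\omega^3$. The leading terms cancel, so $|S|\le Cl^{-2}\rho s^{-5}+Cl^{-3}s^{-4}$.
* If $s\ge1/e$, then $|S|\le Cl^{-2}$.

Put $H(y)=|y|^{-2}(1+|y|)^{-3}$. For $0<\delta\le1$, these bounds give
$$|S-U|\le Cl^{-1}d^{-3}+Cl^{-3}\rho^{-\delta}d^{\delta-4}+Cl^{-2}\rho^{-4}\sum_iH\big((\cdot-x_i)/\rho\big).$$
The function $H$ is radial, integrable and at most $|y|^{-3}$. By Newton's theorem and (1.1),
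$$G_0H(y)\le C\min(|y|^{-2},|y|^{-1})\le C|y|^{\delta-2}.$$
Now take $\delta=N/l$ with $N\ge1$, so that $\rho^{-\delta}=e^N$. We obtain
$$\|\mathsf T_fU-U\|_\delta\le Cl^{-1}+Ce^Nl^{-2},$$
with $C$ independent of $N$. Choosing $N$ large and then $l$ large verifies both hypotheses of Lemma 4. Finally, for fixed radii, $\|U\|$ and $\|f\|$ tend to zero as $(z_1,z_2,\lambda)\to(\infty,\infty,0)$. ∎

### 3.3 Statement and proof of the moment estimates

Fix a compact set $K\subset D$, a number $\eta>0$, and a compact set $\mathcal A\subset\{a\ne0:|\arg a|\le\pi/8\}$. All centres below lie in $K$.

**Proposition 7.**

*(a) Let $k\in\{1,2\}$ and $\|g\|<10^{-3}$. If $k=2$, suppose that $|x_1-x_2|\ge\eta$. For $|a_i|\le a_*$ and any $\alpha\in(0,\pi/4]$,*
$$\Big|\mathbb Q\Big[e^{\langle g,\mathcal I\rangle}\prod_{i\le k}m_{a_i}(x_i,r_i)\Big]\Big|\le C\prod_{i\le k}J(a_i,r_i).$$
*Here $J(a,r)=1$ for $a\in\mathcal A$, and $J(a,r)=\exp\big(((-\operatorname{Re}a)_++4\alpha a_*)L\big)$ otherwise. For fixed $x_i$ and $g$, the expectation converges as the $r_i$ tend to zero. The convergence is uniform in $a_i\in\mathcal A$, and the limit is continuous in the $a_i$.*

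*(b) Let $k\in\{0,1,2\}$, $b>0$ and $\lambda\in\mathbb R$, with $\lambda+k/b<1$. Let $r\le\rho$, with $\rho$ small. If $k=2$, suppose that $2\rho\le|x_1-x_2|\le6\rho$. For $a_i\in\mathcal A$,*
$$\Big|\mathbb Q\Big[e^{\lambda Y_{x_1,\rho}/l}\prod_{i\le k}m_{a_i}(x_i,r)\Big]\Big|\le Cl^C\exp\Big(l\sum_{i\le k}\big(b|a_i|-\operatorname{Re}a_i\big)\Big).$$

*(c) The bound in (b) for $k=1$ still holds with an additional factor $m_{a'}(y,r')$ inside the expectation, where $a'\in\mathcal A$ and $|y-x_1|\ge\eta$.*

*The constants do not depend on the centres or the radii.*

*Proof.* **Step 1: continuation.** For (a), start from $u_g$ and apply Lemma 5 once for each point. For (b), use Lemma 6. For (c), use Lemma 6 with one block, and then add $y$ by Lemma 5.

In each case we obtain a solution $u$ with $|u|\le Cd^{-2}$. It is holomorphic on a parameter domain which is connected, as one sees by sending the $z_i$ radially to infinity. By Assumption 1, $\Psi=e^{\langle u,\mu\rangle}$ is holomorphic and bounded by a constant. Lemmas 2 and 4 give
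$$\Psi=\mathbb Q[e^{\langle f,\mathcal I\rangle}]\tag{3.8}$$
when the $z_i$ are near $\infty$ and $\lambda$ is near $0$.

In cases (b) and (c), set all $z_i=\infty$. The Taylor series of $\mathbb Q[e^{\lambda Y_{x_1,\rho}/l}]$ has nonnegative coefficients and radius of convergence at least $1-1/\Lambda$. The expectation is therefore finite for $\operatorname{Re}\lambda<1-1/\Lambda$. By Hölder's inequality, the right-hand side of (3.8) is holomorphic near the whole slice $\{z_i=\infty\}$. Hence, for $\Lambda$ large, (3.8) holds at our given $\lambda$ for all sufficiently large $z_i$.

**Step 2: contours.** For $A\ge2A_0$, let $\Gamma(A,T)$ be the positively oriented boundary of
$$\{|z|\le A\}\cup\{|z|\le A+(1+\alpha)T,\ |\arg(-z)|\le\alpha\}.$$
On and outside this contour, $|z+t|\ge\frac\alpha3(|z|+t)$ for $0\le t\le T$. The disc of radius $\alpha|z|/12$ about such a point lies in $\Omega_T$. Thus $|Z_T'|\le C$ on the contour, by (3.1) and Cauchy's estimate.

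For a block with radii $(r,\rho)$, define a complex measure on the contour by
$$\nu_a(dz)=\frac1{2\pi i}\,e^{a(Z_T(z)-\ell_r)}Z_T'(z)\,dz .$$
For fixed $T$ we have $Z_T(z)\sim z$ at infinity. We may therefore substitute $\xi=Z_T(z)$ in (2.2), with $z$ on a large circle. We then use (3.8) and deform the circles. Each expectation in the statement becomes
$$\int\Psi\,\prod_i\nu_{a_i}(dz_i).\tag{3.9}$$
For blocks added by Lemma 5, we take $A$ to be a large constant. For those of Lemma 6, we take $A=bl$. This is permitted by (3.7), since $\lambda+k/b<1$.

**Step 3: bounds.** By (3.1),
$$|Z_T(z)-\ell_r-z+l|\le\log|z|+\log(1+l)+C.$$
If $a\in\mathcal A$, then $\operatorname{Re}(az)\le-c|z|$ on the part of the contour where $|z|>A$. The total variation of $\nu_a$ is thus at most
$$C\big(A(1+l)\big)^C\exp\big(|a|A-l\operatorname{Re}a\big).$$
For a block with $\rho=1$, the contour lies within distance $2A+3\alpha L$ of $[-L,0]$. So the total variation is at most $CJ(a,r)$ for every $|a|\le a_*$. All the stated bounds now follow from (3.9).

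**Step 4: convergence.** In case (a), fix the $z_i$ on $\Gamma(A,\infty)$ and let $r_i\to0$. Away from the centres, each $V_i$ is eventually constant and $\varepsilon f\to0$. By (3.6) and dominated convergence, every iterate in Lemma 4 converges pointwise. The contraction rate is uniform, so $u$ converges pointwise, and hence $\Psi$ converges.

By (3.2) and Cauchy's estimate, the density of $\nu_a$ converges to $(2\pi i)^{-1}e^{aZ}Z'$. It is bounded by $Ce^{-c|z|}$, uniformly in $a\in\mathcal A$. The outer arc is therefore negligible, and dominated convergence in (3.9) completes the proof. ∎

We also need the first moment to be nondegenerate.

**Lemma 8.** *Let $\varepsilon=0$, $a>0$ and $y\ne0$. Then $q_{a,r}(y)=\widetilde{\mathbb N}_y[m_a(0,r)]$ has a strictly positive limit $q_a(y)$ as $r\to0$.*

*Proof.* By Lemma 2 with $f=\chi_{0,r}$, using homogeneity in $f$,
$$q_{a,r}=e^{-a\ell_r}\sum_{k\ge1}\frac{a^{k-1}}{(k-1)!}\,v_k.\tag{3.10}$$
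Repeat the preceding proof with one block, $g=0$, and $u(y)$ in place of $\Psi$. The limit exists and equals
$$q_a(y)=\frac1{2\pi i}\int_{\Gamma(A,\infty)}e^{aZ(z)}Z'(z)\,u_z(y)\,dz$$
for any large $A$, where $u_z$ is the limiting solution. It is nonnegative and real analytic in $a>0$.

By (3.6) and Lemma 4, $u_z=V-GV+O(|z|^{-2}d^{-1})$. As $z\to\infty$, we have $zV\to|\cdot|^{-2}$, with domination by $C|\cdot|^{-2}$. The resolvent equation gives $zu_z(y)\to2\pi^2G(0,y)$, where $G(0,y)>0$ is the kernel of $G$.

Take $A=1/a$, substitute $z=\xi/a$, and let $a\downarrow0$. Since $Z(z)=z+O(\log|z|)$ and $Z'\to1$, we obtain $q_a(y)\to2\pi^2G(0,y)$. By analyticity, $q_b(y)>0$ for almost every $b>0$.

Finally, (2.1), (3.10) and the beta integral give
$$q_{a,r}\ge G\int_0^aq_{b,r}\,q_{a-b,r}\,db.$$
Fatou's lemma shows that $q_a(y)>0$ for every $a>0$. ∎

## 4 Application to thick points

Define the set of $a$-thick points by
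$$\mathcal T(a)=\Big\{x\in D:\lim_{r\to0}Y_{x,r}/L^2=a\Big\}.$$
Measures on $D$ are given the vague topology.

**Theorem 9.** *Let $\varepsilon=0$ and $0<a<4$. There is a random Radon measure $M_a$ on $D$ such that, in $\mathbb P$-probability as $r\to0$,*
$$L^{1-a}r^{-a}\,\mathbf 1\{Y_{x,r}\ge aL^2\}\,dx\longrightarrow M_a,\qquad L^{\frac12-a}r^a\,e^{2\sqrt{aY_{x,r}}}\,dx\longrightarrow2\sqrt{\pi a}\;M_a .$$
*Almost surely, the following hold.*

1. *The measure $M_a$ is carried by $\mathcal T(a)$.*
2. *It gives no mass to any Borel set of Hausdorff dimension less than $4-a$.*
3. *For every open $O\subset D$, we have $M_a(O)>0$ if and only if $\mathcal I(O)>0$. In that case, $\dim(\mathcal T(a)\cap O)=4-a$.*

**Theorem 10.** *Let $0<a<4$ and $\varepsilon=2r^2$. As $r\to0$, the law under $\mathbb P^\varepsilon$ of*
$$\Big(\mathcal I,\ L^{1-a}r^{-a}\,\mathbf 1\{Y_{x,r}\ge aL^2\}\,dx\Big)$$
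*converges to the law of $(\mathcal I,\,e^{8a/3}M_a)$ under $\mathbb P^0$.*

**Remark 1.** In Theorem 10, dilate space by $R=1/r$ and time by $R^2$. The system becomes critical binary branching Brownian motion with branching rate one. The variable $Y_{x,r}$ is then eight times the total time spent in $B(Rx,1)$, so our parameter $a$ agrees with that of [7]. The theorem gives the limit law of the thick set, with its volume divided by $R^{4-a}(\log R)^{a-1}$.

**Remark 2.** For planar Brownian motion, the logarithmic factor in the exponential normalisation is $L^{1/2}$ for every thickness [13]. The additional factor $L^{-a}$ here comes from the integral in (3.3).

We prove the two approximations together. Fix $a\in(0,4)$ and put $\gamma=\sqrt a$. For a function $\varphi$ on $\mathbb R$, let
$$n^\varphi(x,r)=\sqrt{\pi L}\;m_a(x,r)\,\varphi\big(\sqrt{Y_{x,r}}-\gamma L\big).$$
Call $\varphi$ *admissible* if it is continuous, $0\le\varphi(s)\le C/(1+s^2)$, $\int\varphi=1$, and its Fourier transform has compact support. Let $\mathcal N$ consist of $m_a$ and all $n^\varphi$ with $\varphi$ admissible.

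**Lemma 11.** *Let $n,n'\in\mathcal N$ and $0<\kappa<a\wedge1$. The following hold for $x,y\in K$ and $r\le\rho$, with $\rho$ small.*

*(a) We have $\mathbb Q[n(x,r)]\le C$. If $|x-y|\ge\eta$ and $g$ is real with $\|g\|<10^{-3}$, then $\mathbb Q[e^{\langle g,\mathcal I\rangle}n(x,r)n'(y,r')]$ is uniformly bounded. As $r,r'\to0$, it converges to a limit that does not depend on $n,n'$.*

*(b) For some $c>0$,*
$$\mathbb Q\big[n(x,r);\ |Y_{x,\rho}/l^2-a|>\kappa\big]\le C\rho^c .$$
*The same holds with an additional factor $n'(y,r')$ if $|x-y|\ge\eta$.*

*(c) If $2\rho\le|x-y|\le6\rho$, then*
$$\mathbb Q\big[n(x,r)n(y,r);\ Y_{x,\rho}\le(a+2\kappa)l^2\big]\le C\rho^{-a-3\kappa}.$$

*Proof.* We first express $n^\varphi$ as an average of the functions $m_b$ over complex $b$. Write $\varphi(s)=\int\hat\varphi(t)e^{2its}dt$, so that $\hat\varphi(0)=1/\pi$. Put $\gamma_t=\gamma+it$. The classical asymptotics of $I_1$ give, uniformly for bounded $t$,
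$$\Phi_{\gamma_t^2}(y)=\frac{y^{1/4}e^{2\gamma_t\sqrt y}}{2\sqrt\pi\,\gamma_t^{3/2}}\big(1+O(y^{-1/2})\big),\qquad y\ge1.\tag{4.1}$$
For $y\le1$, we have $|\Phi_{\gamma_t^2}(y)|\le Cy\le C\Phi_a(y)$. It follows that
$$n^\varphi=\int m_{\gamma_t^2}\,\pi_r(dt)+O\Big(\frac{\sqrt L\,m_a}{1+\sqrt Y}\Big),\tag{4.2}$$
where
$$\pi_r(dt)=\sqrt{\pi L}\;\hat\varphi(t)\,(\gamma_t/\gamma)^{3/2}\,e^{2it\gamma(\ell_r-L)-t^2\ell_r}\,dt .$$
The measures $\pi_r$ have bounded total variation, which concentrates at $0$. Their total mass tends to $1$, because $\ell_r-L=O(\log L)$.

Fix a small $t_0>0$ and put $a_-=(\gamma-t_0)^2$. On $\{\sqrt Y\le\gamma L/4\}$, the same asymptotics give $m_a\le Ce^{-cL}m_{a_-}$. The error in (4.2) is therefore at most
$$CL^{-1/2}(m_a+m_{a_-}).\tag{4.3}$$

There is an admissible $\varphi_0\ge c/(1+s^2)$ with $\hat\varphi_0$ supported in $[-t_0,t_0]$: take a normalised sum of two translates of a Fejér kernel. Every admissible $\varphi$ is at most $C\varphi_0$. Hence every $n\in\mathcal N$ satisfies
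$$0\le n\le\int m_{w^2}\,\pi_r'(dw).\tag{4.4}$$
Here $\pi'_r$ is a deterministic complex measure of bounded total variation, supported on $\{|w-\gamma|\le t_0\}$, and the right-hand side is real. We take $\mathcal A=\{w^2:|w-\gamma|\le t_0\}$.

(a) The bounds follow from (4.4) and Proposition 7(a). For the same reason, the errors (4.3) contribute $o(1)$. Choose $a_*$ to bound $|\gamma_t^2|$ on the support of $\hat\varphi$. Since $-\operatorname{Re}\gamma_t^2=t^2-a$,
$$\int_{|t|>t_0}J(\gamma_t^2,r)\,|\pi_r|(dt)\le C\sqrt L\,\exp\big((4\alpha a_*-\min(t_0^2,a))L\big).$$
This tends to zero if $\alpha$ is small. On $|t|\le t_0$, use the uniform convergence and continuity in Proposition 7(a). The limit is the one obtained for $n=n'=m_a$.

(b) Let $a'=a\pm\kappa$ and $b=\sqrt{a'/a}$. Take $\lambda$ slightly smaller than $1-1/b$, with the same sign as $a'-a$. The indicator of the corresponding deviation is at most $\exp(\lambda Y_{x,\rho}/l-\lambda a'l)$. Apply (4.4) and Proposition 7(b) or (c). As $t_0\downarrow0$ and $\lambda\uparrow1-1/b$, the coefficient of $l$ in the exponent tends to
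$$a(b-1)-a'(1-1/b)=-(\sqrt{a'}-\sqrt a)^2<0 .$$

(c) The indicator is at most $\exp((a+2\kappa)l-Y_{x,\rho}/l)$. Apply (4.4) and Proposition 7(b) with $k=2$ and $\lambda=-1$. Any $b>1$ is allowed. Take $b$ close to $1$ and $t_0$ small. ∎

The next proposition is the main step. We discard points that are too thick at some intermediate scale. By Lemma 11(b) this costs little mass, and by Lemma 11(c) it makes the second moment integrable near the diagonal. Away from the diagonal, Lemma 11(a) shows that all our approximations agree.

**Proposition 12.** *For $n,n'\in\mathcal N$ and $\psi\in C_c(D)$,*
$$\mathbb Q\Big[\Big|\int\psi(x)\big(n(x,r)-n'(x,r')\big)\,dx\Big|\Big]\longrightarrow0\qquad\text{as }r,r'\to0 .$$

*Proof.* Choose $K$ with the support of $\psi$ in its interior.

**Step 1: truncation.** Fix a small $\kappa>0$ and set $\rho_j=e^{-\kappa j}$. Let $\vartheta$ be continuous on $[0,\infty)$, with $\mathbf 1_{[0,a+\kappa]}\le\vartheta\le\mathbf 1_{[0,a+2\kappa]}$. For a large integer $j_0$, put
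$$\tilde n(x,r)=n(x,r)\prod_{j\ge j_0:\ \rho_j\ge r}\vartheta\big(Y_{x,\rho_j}/(\kappa j)^2\big).$$
Lemma 11(b) gives
$$\mathbb Q[n(x,r)-\tilde n(x,r)]\le C\sum_{j\ge j_0}\rho_j^c.\tag{4.5}$$
It therefore suffices to prove, for fixed $j_0$, that $\int\psi E\to0$ in $L^2(\mathbb Q)$, where $E(x)=\tilde n(x,r)-\tilde n'(x,r')$.

**Step 2: a two-point bound.** We claim that, for small $r$ and some $a_\kappa=a+O(\kappa)$,
$$\mathbb Q[\tilde n(x,r)\tilde n(y,r)]\le C|x-y|^{-a_\kappa},\qquad x,y\in K,\tag{4.6}$$
where $C$ may depend on $j_0$. There are three cases.

* If $|x-y|\ge2\rho_{j_0}$, use Lemma 11(a).
* If $6r\le|x-y|<2\rho_{j_0}$, choose $j\ge j_0$ with $2\rho_j\le|x-y|\le6\rho_j$. Then $\rho_j\ge r$, and Lemma 11(c) applies.
* If $|x-y|<6r$, use the truncation at a scale $\rho_j\in[r,e^\kappa r]$. It forces $Y_{y,r}\le e^{4\kappa}(a+2\kappa)L^2$. By (4.1), $\tilde n(y,r)\le Cr^{-a_\kappa}$. Now use $\mathbb Q[n(x,r)]\le C$.

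Since $a<4$, we may take $\kappa$ small enough that $a_\kappa<4$.

**Step 3: near the diagonal.** Partition space into cubes $Q$ of side $\eta$. Then
$$\iint_{K^2\cap\{|x-y|<\eta\}}|E(x)E(y)|\,dx\,dy\le C\sum_Q\Big[\Big(\int_{Q\cap K}\tilde n\Big)^2+\Big(\int_{Q\cap K}\tilde n'\Big)^2\Big].$$
By (4.6), the expectation is at most $C\eta^{4-a_\kappa}$, uniformly in $r,r'$.

**Step 4: away from the diagonal.** Fix $x,y$ with $|x-y|\ge\eta$, and expand $\mathbb Q[E(x)E(y)]$ into four terms. They are uniformly bounded by Lemma 11(a). In each term, retain only the truncation factors with $j\le j_1$. By Lemma 11(b), the error is at most $C\sum_{j>j_1}\rho_j^c$ when $j_1$ is large.

The retained product is a bounded continuous function of the vector $(Y_{x,\rho_j},Y_{y,\rho_j})_{j_0\le j\le j_1}$. Consider the four finite measures obtained by weighting the law of this vector with the untruncated products. By Lemma 11(a), their moment generating functions converge near the origin to the same limit. They therefore have the same weak limit, and the four terms cancel.

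Letting $j_1\to\infty$ gives $\mathbb Q[E(x)E(y)]\to0$. Bounded convergence on $\{|x-y|\ge\eta\}$, followed by $\eta\to0$ in Step 3, completes the proof. ∎

*Proof of Theorem 9.* **Step 1: the two approximations.** This step applies for every $\varepsilon$. Let $\varphi_*(s)=2\gamma e^{-2\gamma s}\mathbf 1\{s\ge0\}$, which has integral one. It lies between two Schwartz functions with arbitrarily close integrals.

Any Schwartz function can be approximated by one with compactly supported Fourier transform, with error at most an arbitrarily small multiple of $\varphi_0$. Thus $\varphi_*$ lies between two linear combinations of admissible functions with arbitrarily close integrals. By monotonicity in $\varphi$ and Lemma 11(a), Proposition 12 also holds for $n=n^{\varphi_*}$.

Now set
$$n_1=e^{-4a\varepsilon/(3r^2)}L^{1-a}r^{-a}\,\mathbf 1\{Y\ge aL^2\},\qquad n_2=e^{-4a\varepsilon/(3r^2)}\,\frac{L^{\frac12-a}r^a\,e^{2\gamma\sqrt Y}}{2\sqrt{\pi a}} .$$
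On $\{|Y/L^2-a|\le\kappa\}$, formula (4.1) gives
$$n_1=(1+O(\kappa)+o(1))\,n^{\varphi_*},\qquad n_2=(1+O(\kappa)+o(1))\,m_a .$$
On the complementary event, all four quantities are at most $C\sqrt L\,(m_a+r^a)$. Their expectations on that event tend to zero, by Lemma 11(b) with $\rho=r$. Hence Proposition 12 holds for $n=n_1$ and $n=n_2$.

**Step 2: existence.** From now on, $\varepsilon=0$. Write $M_{a,r}(dx)=m_a(x,r)\,dx$. By Proposition 12, $\langle\psi,M_{a,r}\rangle$ converges in $L^1(\mathbb Q)$ for every $\psi\in C_c(D)$. Using a countable dense family of test functions, $M_{a,r}$ converges in probability to a random Radon measure $M_a$. Step 1 and Lemma 1(a) give both limits in the statement.

**Step 3: thickness.** For fixed $\rho$, consider the set of $x$ in the interior of $K$ for which
$$Y_{x,\rho}>(a+\kappa)l^2\qquad\text{or}\qquad4\rho^{-4}\mathcal I(\bar B(x,\rho))<(a-\kappa)l^2 .$$
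This set is open. Apply Lemma 11(b) and Fatou's lemma along a sequence on which $M_{a,r}\to M_a$ almost surely. The expected $M_a$-mass of the set is at most $C\rho^c$.

This is summable along $\rho_j=e^{-\kappa j}$. So $M_a$-almost every point lies in only finitely many of these sets. Interpolating between consecutive radii by monotonicity, and letting $\kappa\to0$, proves assertion 1.

**Step 4: dimension.** The proof of Proposition 12 shows that $\tilde m_a(x,r)\,dx$ converges on the interior of $K$ to a measure $M_a^{j_0}\le M_a$. By (4.6) and lower semicontinuity, this measure has finite energy of every order below $4-a_\kappa$. It therefore vanishes on all Borel sets of dimension less than $4-a_\kappa$. By (4.5), the measures $M_a^{j_0}$ exhaust $M_a$ as $j_0\to\infty$. Letting $\kappa\to0$ proves assertion 2.

For the upper bound, let $x\in\mathcal T(a)$ lie in the interior of $K$. For all large $j$, a nearest point $x'\in\kappa\rho_j\mathbb Z^4$ satisfies
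$$Y_{x',\rho_j}\ge(1-\kappa)^5a(\kappa j)^2.$$
Apply Proposition 7(b) with $k=0$ and $\lambda=1-\kappa$. The expected number of such grid points in $K$ is at most $Cj^C\rho_j^{-4+(1-\kappa)^6a}$. Covering by the corresponding balls and letting $\kappa\to0$ gives $\dim\mathcal T(a)\le4-a$ almost surely.

**Step 5: support.** If $\mathcal I(O)=0$, then clearly $M_a(O)=0$. For the converse we use $\Phi_a(y+y')\ge\Phi_a(y)+\Phi_a(y')$. It implies that $M_{a,r}$ dominates the sum of the corresponding measures for the individual clusters in (F2).

Fix a ball $B$ whose closure avoids $0$, and take $\mu=\delta_0$ for the moment. The domination gives
$$\widetilde{\mathbb N}_0\big[M_{a,r}(B);\,M_{a,r}(B)>N\big]\le\mathbb Q\big[M_{a,r}(B);\,M_{a,r}(B)>N\big].$$
By the $L^1$ convergence in Step 2, the right-hand side tends to zero as $r\to0$ and then $N\to\infty$. By Lemma 8 and Fatou's lemma, $\liminf_r\widetilde{\mathbb N}_0[M_{a,r}(B)]>0$. Therefore
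$$c_*:=\liminf_{r\to0}\mathbb N_0\big[1-e^{-M_{a,r}(B)}\big]>0 .$$

Under the scaling in (F2), the value of $M_{a,sr}(sB)$ for the rescaled cluster is $(s^{4+a}+o(1))M_{a,r}(B)$, with a deterministic factor. Let $O$ be a ball with closure in $D$, and let $y\in O$. Then $y+sB\subset O$ for small $s$, and so
$$\lim_{\lambda\to\infty}\liminf_{r\to0}\mathbb N_y\big[1-e^{-\lambda M_{a,r}(O)}\big]\ge s^{-2}c_* .$$
Since $s$ is arbitrarily small, the left-hand side is infinite.

Return to a general $\mu$. By (F2) and the domination,
$$\mathbb P\big[e^{-\lambda M_{a,r}(O)}\,\big|\,X_s,\ s\le t\big]\le\exp\Big(-\int_OX_t(dy)\,\mathbb N_y\big[1-e^{-\lambda M_{a,r}(O)}\big]\Big).$$
Let $r\to0$ and then $\lambda\to\infty$, using Fatou's lemma. We find that $M_a(\bar O)>0$ almost surely on $\{X_t(O)>0\}$.

By weak continuity, $\mathcal I(O)>0$ implies that $X_t(O)>0$ for some rational $t$. Taking all rational balls proves the first part of assertion 3. The second part follows from assertions 1 and 2 and the upper bound in Step 4. ∎

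*Proof of Theorem 10.* For $\varepsilon=2r^2$, we have $n_1=e^{-8a/3}L^{1-a}r^{-a}\mathbf 1\{Y\ge aL^2\}$. Step 1 above and Lemma 1(b) give, for $\psi\in C_c(D)$ and $\kappa>0$,
$$\lim_{r'\to0}\limsup_{r\to0}\ \mathbb P^{\varepsilon}\Big(\Big|\int\psi(x)\big(n_1(x,r)-m_a(x,r')\big)\,dx\Big|>\kappa\Big)=0 .$$

For fixed $r'$, the integral $\int\psi(x)\Phi_a(Y_{x,r'})\,dx$ is a weakly continuous function of $\mathcal I$. Indeed, a finite measure gives no mass to $\partial B(x,r')$ for Lebesgue-almost every $x$. Also $\ell_{r'}$ is continuous in $\varepsilon$. By (F1), the law of $(\mathcal I,\int\psi\,m_a(\cdot,r'))$ converges as $r\to0$ to its law under $\mathbb P^0$.

Under $\mathbb P^0$, the second coordinate tends in probability to $\langle\psi,M_a\rangle$ as $r'\to0$. Together, these facts show that $(\mathcal I,\int\psi\,n_1)$ converges in law to $(\mathcal I,\langle\psi,M_a\rangle)$ for every $\psi\in C_c(D)$. This proves the theorem. ∎
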